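\documentclass{amsart}

\usepackage{amssymb, latexsym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title[The dimension of bounded diagonal orbits]
{The Dimension of Bounded Diagonal Orbits\\
over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

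\begin{abstract}
Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that, for $n\geq 3$, the real unimodular lattices of rank $n$ with a bounded diagonal orbit form a set of Hausdorff dimension $n-1$. Einsiedler, Lindenstrauss and Mohammadi \cite{ELM} later extended the underlying measure classification to $\Fq((t^{-1}))$, without a counterpart of the dimension formula. We prove that over $\Fq((t^{-1}))$ the dimension is exactly $2n-2$. More precisely, the dimensions of the nonempty compact invariant sets are the numbers $n-1+(n-r)/\ell$ with $r\mid n$ and $\ell\geq 1$. Each value above $n-1$ is produced by a quotient of a skew polynomial ring, and each compact invariant set of such a dimension contains a set of the same dimension arising from a division algebra.
\end{abstract}
\maketitle

\section{INTRODUCTION}

A \emph{lattice} in $k^n$, where $k=\Fq((t^{-1}))$, is the $\Fq[t]$-span of a basis. The lattices having a basis of determinant one form the space $X=\SL_n(k)/\SL_n(\Fq[t])$, on which the diagonal subgroup $A$ of $\SL_n(k)$ acts. An orbit $A\Lambda$ is \emph{bounded}, that is, relatively compact, exactly when $|v_1\cdots v_n|$ is bounded away from zero on the nonzero vectors $v\in\Lambda$. Throughout we assume $n\geq 3$.

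In 1955, Cassels and Swinnerton-Dyer \cite{CSD} studied the real version of this condition. Their work led to the conjecture, stated in dynamical form by Margulis \cite{Margulis}, that every bounded orbit in $\SL_n(\mathbb{R})/\SL_n(\mathbb{Z})$ is closed. In 2006, Einsiedler, Katok and Lindenstrauss \cite{EKL} classified the invariant measures of positive entropy. They deduced that the union of all bounded orbits has Hausdorff dimension $n-1$, which is the dimension of a single orbit.

In 2020, Einsiedler, Lindenstrauss and Mohammadi \cite{ELM} proved a measure classification for $X$. It has to allow for measures attached to the infinitely many closed subfields of $k$, and it does not say which of these can have compact support. As noted in \cite{ANL} for Littlewood's problem, it is therefore not clear that the real dimension statements carry over. In 2025, Huang and Shi \cite{HS} found a bounded orbit which is not closed, for $n=4$ in characteristic three. To our knowledge the dimension of the set of bounded orbits has not been determined for any $n\geq3$ and any $q$.

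We solve this problem with an idea from the theory of semifields. Lavrauw and Sheekey \cite{LS}, following Ore \cite{Ore} and Petit \cite{Petit}, use two properties of a \emph{skew polynomial ring}: its quotient by an irreducible polynomial has no zero divisors, and the ring is represented by matrices, the indeterminate acting as a semilinear map. We apply these facts over a subfield of $\Fq(t)$, with matrices over the completion at infinity in place of matrices over a finite field. Nonzero elements then have determinant of absolute value at least one, and this makes whole families of orbits bounded. Most of the paper is devoted to the converse: up to dimension, division algebras account for everything. Theorems \ref{thm:exist}, \ref{thm:compact} and \ref{thm:dim} combine to give the following.

\begin{theorem}\label{thm:main1}
Let $Y$ be a nonempty compact $A$-invariant subset of $X$. Then the Hausdorff and box dimensions of $Y$ coincide, and
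\[
\dim Y=n-1+\frac{n-r}{\ell}
\]
for some divisor $r$ of $n$ and some integer $\ell\geq 1$. All of these values occur. If $\dim Y>n-1$, then $Y$ contains a compact invariant set of the same dimension arising from a division algebra of degree $n/r$.
\end{theorem}

Taking $r=\ell=1$ we obtain the function field counterpart of the theorem of Einsiedler, Katok and Lindenstrauss.

\begin{theorem}\label{thm:main2}
For every prime power $q$ and every $n\geq 3$, the set of lattices in $X$ with bounded $A$-orbit has Hausdorff dimension $2n-2$.
\end{theorem}

The one deep result on which we rely is the classification in \cite{ELM}.

\section{Lattices and diagonal orbits}

This section fixes notation and lists the results that we quote. Let $p$ be the characteristic, put $F=\Fq(t)$ and $G=\SL_n(k)$, and normalise $|t|=q$. For $i\neq j$ write $u_{ij}(s)=1+sE_{ij}$, where $E_{ij}$ is a matrix unit. For $N\geq 1$ let $K_N$ be the group of $g\in G$ such that all entries of $g-1$ have absolute value at most $q^{-N}$. We give $X$ the metric whose balls of radius $q^{-N}$ are the $K_N$-orbits. Each map $g\mapsto g\Lambda$ is then locally bi-Lipschitz, and $k$ has dimension one.

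A \emph{local subfield} of $k$ is an infinite closed subfield. We use the following standard facts (see \cite{Weil} for the first two).
\begin{itemize}
\item[(F1)] A local subfield $k'$ has finite index $m=[k:k']$. Its Haar measure gives mass comparable to $\varepsilon^{1/m}$ to a ball of radius $\varepsilon$. Hence a product of $j$ lines $sk'$, $s\in k^\times$, has dimension $j/m$.
\item[(F2)] If $\FF$ is a finite field, a discrete $\FF[y]$-submodule of a finite-dimensional space over $\FF((y^{-1}))$ is freely generated by linearly independent vectors. It is cocompact if and only if it spans the space.
\item[(F3)] If $A\Lambda$ is bounded, then no nonzero vector of $F\Lambda$ has a zero coordinate. (Otherwise $A$ would shrink a nonzero vector of $\Lambda$ to $0$.)
\end{itemize}

\begin{theorem}[Einsiedler--Lindenstrauss--Mohammadi \cite{ELM}, Theorem 1.1]\label{thm:elm}
Let $\mu$ be an ergodic $A$-invariant probability measure on $X$ with $h_\mu(a)>0$ for some $a\in A$. Then there are a closed subgroup $\Sigma\leq G$ with $A/(A\cap\Sigma)$ compact, and a closed orbit $\Sigma\Lambda$ carrying a $\Sigma$-invariant probability measure $\nu$, such that
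\[
\mu=\int_{A/(A\cap\Sigma)}a_*\nu\,da .
\]
\end{theorem}

\begin{theorem}[Willis \cite{Willis}]\label{thm:willis}
Let $a$ be an element of a totally disconnected locally compact group. There is a compact open subgroup $U$ such that $U=U_+U_-$, where $U_\pm=\bigcap_{l\geq 0}a^{\pm l}Ua^{\mp l}$.
\end{theorem}

\section{Invariant sets from skew polynomial rings}\label{sect:skew}

In this section we construct compact invariant sets and compute their dimension. We begin with the structure that we are looking for.

\begin{definition}
Let $n=re$ with $e\geq 2$. A \emph{block algebra of type $(e,m)$} is a ring
\[
\cB=c\,\bigl(M_e(k_1)\oplus\dots\oplus M_e(k_r)\bigr)\,c^{-1}\subset M_n(k),
\]
where $c\in\GL_n(k)$ is a monomial matrix and $k_1,\dots,k_r$ are local subfields of index $m$. We put $H(\cB)=c\,(\SL_e(k_1)\times\dots\times\SL_e(k_r))\,c^{-1}$. A lattice $\Lambda$ is a \emph{division lattice} for $\cB$ if the discrete ring
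\[
\cD(\Lambda)=\{b\in\cB ~|~ b\Lambda\subset\Lambda\}
\]
is cocompact in $(\cB,+)$ and all its nonzero elements are invertible matrices.
\end{definition}

\begin{lemma}\label{lem:cyclic}
The field $\Fq(y)$ has a cyclic extension of degree $n$ in which the infinite place splits completely and the prime $y$ is inert.
\end{lemma}

\begin{proof}
For a nonconstant monic $P\in\Fq[y]$ there is an abelian extension of $\Fq(y)$ with group $(\Fq[y]/P)^\times/\Fq^\times$ in which the infinite place splits completely. In it, a monic prime not dividing $P$ is unramified and has its own class as Frobenius element \cite{Hayes}.

Write $n=n'p^s$ with $p\nmid n'$. Choose $d\geq 2$ with $q^d\equiv 1 \bmod n'(q-1)$, and let $P$ be the minimal polynomial of a generator of $\FF_{q^d}^\times$. The group is then generated by $y$ and has order divisible by $n'$. If $s\geq1$, take also $P=(y-1)^{p^s}$. This group has exponent $p^s$ and $y$ has order $p^s$ in it, so $y$ generates a direct factor. We obtain cyclic extensions of degrees $n'$ and $p^s$ with the required splitting behaviour, and we take their compositum.
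\end{proof}

\begin{theorem}\label{thm:exist}
Let $e\geq 2$ divide both $n$ and $m$. Then $X$ contains a division lattice for some block algebra of type $(e,m)$.
\end{theorem}

\begin{proof}
Put $y=t^m$, $k'=\Fq((y^{-1}))$ and $r=n/e$. Let $M\subset k'$ be the field of Lemma \ref{lem:cyclic}, let $\sigma$ generate its Galois group, and let $\cO_M$ be the integral closure of $\Fq[y]$ in $M$. The automorphism $\tau=\sigma^r$ has order $e$. Consider the skew polynomial ring $R=\cO_M[x;\tau]$, in which $xz=\tau(z)x$. The element $x^e-y$ is central, and we put
\[
\cD=R/R(x^e-y).
\]
As $y$ is inert, $\mathrm{ord}_y$ is a $\tau$-invariant valuation of $M$. For a nonzero element $\sum_{l<e}z_lx^l$, the minimum of $e\,\mathrm{ord}_y(z_l)+l$ is attained at just one index, and so this minimum is additive on products. Hence $\cD$ has no zero divisors, and $D=\Fq(y)\otimes_{\Fq[y]}\cD$ is a division algebra.

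Index the coordinates of $k^n$ by pairs $(\rho,l)$ with $0\leq\rho<r$ and $0\leq l<e$. Let $z\in\cO_M$ and $x$ act by
\[
(zv)_{\rho,l}=\sigma^\rho\tau^l(z)\,v_{\rho,l},\qquad
(xv)_{\rho,l}=\begin{cases}v_{\rho,l+1}&\text{if }l<e-1,\\ y\,v_{\rho,0}&\text{if }l=e-1.\end{cases}
\]
This defines a homomorphism from $\cD$ to $\cB_0=M_e(k')^r$. We have $\cB_0=\bigoplus_{l<e}Cx^l$, where $C\simeq k'^n$ is the diagonal subalgebra, and $\cO_M$ is discrete and cocompact in $C$. So $\cD$ embeds in $\cB_0$ as a discrete cocompact subring.

Put $s=t^{m/e}$, and for $z\in\cO_M$ let $w(z)$ be the vector with coordinates $s^l\sigma^\rho\tau^l(z)$. The $\Fq[t]$-span $\Lambda_0$ of these vectors is a lattice. Since
\[
z'w(z)=w(z'z),\qquad xw(z)=s\,w(\tau(z)),
\]
it is stable under $\cD$. By (F2) we get $\cD\subset\cD(\Lambda_0)\subset D$, so $\Lambda_0$ is a division lattice for $\cB_0$. Finally choose a diagonal matrix $c$ with $c\Lambda_0\in X$, and replace $\cB_0$ by $c\cB_0c^{-1}$.
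\end{proof}

The first part of the next proof is the classical compactness argument for unit groups of division algebras (see \cite{Weil}, Chapter IV).

\begin{theorem}\label{thm:compact}
Let $\Lambda\in X$ be a division lattice for a block algebra $\cB$ of type $(e,m)$, and let $H=H(\cB)$. Then the closure of $AH\Lambda$ is compact, and both it and $AH\Lambda$ have Hausdorff dimension
\[
n-1+\frac{n(e-1)}{m}.
\]
\end{theorem}

\begin{proof}
Let $\cB^1=\{b\in\cB ~|~ |\det b|=1\}$. Left multiplication by $b$ scales Haar measure on $\cB$ by $|\det b|^{e/m}$, so $\cB^1$ preserves it. Fix a compact open additive subgroup $\Omega\subset\cB$ whose volume exceeds the covolume of $\cD(\Lambda)$. For each $b\in\cB^1$ there is a nonzero $d\in\cD(\Lambda)$ with $bd\in\Omega$. The index of $\Lambda$ in $d^{-1}\Lambda$ is $|\det d|=|\det bd|$, which is bounded. So $d^{-1}\Lambda$ is one of finitely many lattices $d_i^{-1}\Lambda$. As $b\Lambda=(bd)d^{-1}\Lambda$, we get
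\[
\cB^1\Lambda=\bigcup_i\,\{\omega d_i^{-1}\Lambda ~|~ \omega\in\Omega,\ |\det\omega|=|\det d_i|\},
\]
which is compact in the space of all lattices.

Let $\tilde A$ be the group of diagonal matrices with $|\det|=1$. Then $\tilde A\cap\cB^1$ is cocompact in $\tilde A$, and $\tilde AH=\tilde A\cB^1$. Hence $\tilde AH\Lambda\cap X$ is compact. It is the union of the sets $A\,\diag(\zeta,1,\dots,1)H\Lambda$ for $\zeta\in\Fq^\times$. It now suffices to find the dimension of $AH\subset G$, since each of these sets is a locally bi-Lipschitz image of $AH$.

Let $H^\pm$ be the groups of upper and lower unipotent triangular matrices in $H$. Together they have $re(e-1)=n(e-1)$ free entries, each running over a line $sk_\rho$. The product map $A\times H^-\times H^+\to G$ is injective and locally bi-Lipschitz, and countably many right translates of its image cover $AH$. The formula follows from (F1).
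\end{proof}

\section{Root subgroups}\label{sect:roots}

We now turn to the converse. In this section and the next, $\mu$ is an ergodic $A$-invariant probability measure with \emph{compact support}, such that $h_\mu(a)>0$ for some $a\in A$. Take $\Sigma$ and $\Lambda$ from Theorem \ref{thm:elm} and put $A'=A\cap\Sigma$. Then $\Sigma\Lambda$ is compact, $\supp\,\mu=A\Sigma\Lambda$, and $\Sigma$ is unimodular because it contains a lattice subgroup. For $i\neq j$ define
\[
V_{ij}=\{s\in k ~|~ u_{ij}(s)\in\Sigma\}.
\]
Since $A'$ is cocompact in $A$, for any integers $\kappa_1,\dots,\kappa_n$ there is $a\in A'$ such that $\log|a_i/a_j|$ is a fixed positive multiple of $\kappa_i-\kappa_j$ for all $i,j$. We say that such an $a$ has \emph{weights} $\kappa_i$.

The closed additive group $V_{ij}$ is stable under multiplication by $a_i/a_j$ for all $a\in A'$. So it is a vector space over the local subfield $\Fp((\lambda))$, whenever $\lambda=a_j/a_i$ has $|\lambda|<1$. Taking commutators gives
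\begin{equation}\label{eq:comm}
V_{ij}V_{jl}\subset V_{il}\qquad\text{for distinct }i,j,l.
\end{equation}

\begin{lemma}\label{lem:open}
The subgroup $\Sigma_0$ generated by $A'$ and the groups $u_{ij}(V_{ij})$ is open in $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $g\in\Sigma$, that $a\in A'$ has weights $\kappa_i$, and that $g_{ij}=0$ whenever $\kappa_i>\kappa_j$. We have $z^{l!}\to 1$ for every $z\in k$ with $|z|=1$. So $a^{l!}ga^{-l!}$ converges to the matrix obtained from $g$ by deleting the entries with $\kappa_i<\kappa_j$, and this matrix lies in $\Sigma$.

We claim that each upper triangular $g\in\Sigma$ lies in $\Sigma_0$. By the above its diagonal part is in $A'$, so we may assume that $g\neq1$ is unipotent. Regard the nonzero entries above the diagonal as the edges of an acyclic directed graph, and choose an edge $(i,j)$ with $j-i$ minimal. There is no other path from $i$ to $j$. Hence there are weights with $\kappa_i=\kappa_j$ which increase strictly along all other edges, and therefore $u_{ij}(g_{ij})\in\Sigma$. Left multiplication by $u_{ij}(-g_{ij})$ removes the entry $(i,j)$, and otherwise changes only entries further from the diagonal. The claim follows by induction. The same holds for lower triangular elements.

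Now apply Theorem \ref{thm:willis} to $\Sigma$ and an element of $A'$ with strictly increasing weights. The elements of $U_+$ and $U_-$ are triangular, so $U\subset\Sigma_0$.
\end{proof}

The compact set $\Sigma\Lambda$ is thus a finite union of compact $\Sigma_0$-orbits. By ergodicity, one of the corresponding compact sets $A\Sigma_0\Lambda'$ is the support of $\mu$. Also $\Sigma_0$ is unimodular. From now on we may therefore assume that $\Sigma=\Sigma_0$.

\begin{lemma}\label{lem:sym}
If $V_{ij}\neq 0$, then $V_{ji}\neq 0$.
\end{lemma}

\begin{proof}
Suppose $V_{ji}=0$, and let $I=\{i\}\cup\{l ~|~ V_{li}\neq 0\}$, so that $j\notin I$. By \eqref{eq:comm}, $\Sigma$ preserves the coordinate subspace indexed by $I$. Take $a\in A'$ with weight $0$ on $I$ and weight $1$ elsewhere. Conjugation by $a$ maps the compact open subgroup $\Sigma\cap K_1$ into itself. The image misses $u_{ij}(s)$, where $s\in V_{ij}$ has maximal absolute value subject to $|s|\leq q^{-1}$. This contradicts unimodularity.
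\end{proof}

The next lemma is a very special case of the results of Pink \cite{Pink}, which are also used in \cite{ELM}. We give a direct proof.

\begin{lemma}\label{lem:field}
If $0\neq s\in V_{ij}$, then there is a local subfield $k_{ij}$ with $V_{ij}=sk_{ij}$ and $V_{ji}=s^{-1}k_{ij}$.
\end{lemma}

\begin{proof}
Take $a\in A'$ such that $\lambda=a_j/a_i$ has $|\lambda|<1$, and let $s'\in V_{ji}$. In rows and columns $i,j$ we have
\[
a^l\,u_{ij}(s)\,u_{ji}(\lambda^ls')\,u_{ij}(-s)\,a^{-l}
=\begin{pmatrix}1+\lambda^lss'&-s^2s'\\ \lambda^{2l}s'&1-\lambda^lss'\end{pmatrix},
\]
which tends to $u_{ij}(-s^2s')$. So $s^2V_{ji}\subset V_{ij}$. By Lemma \ref{lem:sym} the same argument applies with $i$ and $j$ interchanged. Comparing dimensions over $\Fp((\lambda))$, we get $s^2V_{ji}=V_{ij}$ for every nonzero $s\in V_{ij}$.

Fix $s$ and put $W=s^{-1}V_{ij}=sV_{ji}$. Then $1\in W$, and $w^2W\subset W$ for all $w\in W$. The set $k''=\{z\in k ~|~ zW\subset W\}$ is a local subfield, which is contained in $W$ and contains the squares of the elements of $W$. If $p\neq 2$, the identity $2w=(w+1)^2-w^2-1$ gives $W=k''$. If $p=2$, then $W$ is a $k''$-space between $k''$ and the field $\{z\in k ~|~ z^2\in k''\}$, which has degree at most two over $k''$. In either case $W$ is a field.
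\end{proof}

By \eqref{eq:comm} and Lemma \ref{lem:sym}, the indices fall into \emph{blocks} $I_1,\dots,I_r$, two distinct indices lying in the same block exactly when $V_{ij}\neq 0$. For distinct $i,j,l$ in one block,
\[
k_{ij}V_{il}=V_{ij}V_{ji}V_{il}\subset V_{il},
\]
so $k_{ij}\subset k_{il}$. Hence all the fields belonging to $I_\rho$ are equal to a single field $k_\rho$. If $|I_\rho|=1$ we put $k_\rho=k$. Fix $i_0\in I_\rho$, put $c_{i_0}=1$, and write $V_{ii_0}=c_ik_\rho$. Then $V_{ij}=c_ic_j^{-1}k_\rho$ by \eqref{eq:comm}.

With $e_\rho=|I_\rho|$, we have found a monomial matrix $c$ such that
\begin{equation}\label{eq:sigma}
\Sigma=A'H,\qquad H=c\prod_\rho\SL_{e_\rho}(k_\rho)\,c^{-1}.
\end{equation}
Put $\cB=c\bigoplus_\rho M_{e_\rho}(k_\rho)\,c^{-1}$ and $\cM=c\bigoplus_\rho M_{e_\rho}(k)\,c^{-1}$. We identify the centre of $\cM$ with $k^r$. For $a\in A'$ and $i,j\in I_\rho$ we have $a_i/a_j\in k_\rho$. Consequently
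\begin{equation}\label{eq:zb}
\text{each }g\in\Sigma\text{ has the form }zb,\text{ with }z\in(k^\times)^r\text{ and }b\in\cB^\times .
\end{equation}
Some $e_\rho$ is at least two. For otherwise $\supp\,\mu$ would be a single compact $A$-orbit, on which every element of $A$ has entropy zero.

\section{Homogeneous sets and division algebras}\label{sect:converse}

We keep the notation of the previous section and show that $\Lambda$ is a division lattice for $\cB$. Let $\Delta$ be the stabiliser of $\Lambda$ in $\Sigma$, which is cocompact in $\Sigma$. The following observation takes the place of the Borel density theorem.

\begin{lemma}\label{lem:bounded}
Let $\Sigma$ act linearly and continuously on a finite-dimensional space over $\FF((y^{-1}))$, with $\FF$ finite. Let $W$ be the span of a discrete $\Delta$-invariant $\FF[y]$-submodule, and let $w$ be the exterior product of a basis of $W$. Then $\Sigma w$ is bounded.
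\end{lemma}

\begin{proof}
By (F2), $\Delta$ acts on $w$ through the finite group $\FF[y]^\times$. Moreover $\Sigma/\Delta$ is compact.
\end{proof}

Let $\Tr:\cM\to k^r$ be the map which takes the trace of each block.

\begin{lemma}\label{lem:centre}
The $F$-algebra $\cA$ spanned by $\Delta$ is simple, and its centre $L$ satisfies $L\otimes_Fk=k^r$. All the $e_\rho$ are equal to one integer $e\geq2$. Moreover $\Tr(\Delta)$ lies in the integral closure $\cO_L$ of $\Fq[t]$ in $L$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:bounded} to left multiplication on $M_n(k)$ and to the $\Fq[t]$-span of $\Delta$, which is discrete because it preserves $\Lambda$. The polynomial map $s\mapsto u_{ij}(s)w$ is bounded on $V_{ij}$, so it is constant if $V_{ij}\neq0$. Every nontrivial algebraic character of $A$ is unbounded on $A'$, so $A$ also fixes $w$. Thus the $k$-span of $\Delta$ contains $1$ and is stable under $A$ and $H$. It is therefore equal to $\cM$.

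Since $\cA\subset\mathrm{End}_F(F\Lambda)$, we get $\cA\otimes_Fk=\cM$. So $\cA$ is semisimple and $L\otimes_Fk=k^r$. If a nonzero element of $L$ had a zero component in $k^r$, its image on $F\Lambda$ would contradict (F3). Hence $L$ is a field and $\cA$ is central simple over $L$. All the $e_\rho$ are equal to its degree, and $\Tr$ restricts to its reduced trace. The last assertion holds because the elements of $\Delta$ are integral over $\Fq[t]$.
\end{proof}

Put $\Lambda'=\cO_L\Lambda$. This is a $\Delta$-invariant lattice containing $\Lambda$ with finite index. Put
\[
\cD=\{b\in\cB ~|~ b\Lambda'\subset\Lambda'\}.
\]
By \eqref{eq:zb}, the discrete ring $\cD$ is stable under conjugation by $\Delta$. For $\gamma\in\Delta$ it contains $\Tr(\gamma^{-1})\gamma$ and $\Tr(\gamma^{-1})\Tr(\gamma)$, because the factor $z$ of \eqref{eq:zb} cancels in these products.

\begin{lemma}\label{lem:cocompact}
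The ring $\cD$ contains an element $y=(y_1,\dots,y_r)$ of the centre of $\cB$ with $|y_\rho|>1$ for all $\rho$. Moreover $\cD$ is cocompact in $\cB$.
\end{lemma}

\begin{proof}
Take $a\in A'$ with distinct weights. The group $\Sigma\cap K_1$ has finitely many orbits on $\Sigma\Lambda$, so $\gamma=a^{-l}ua^{l'}\in\Delta$ for some $l<l'$ and $u\in\Sigma\cap K_1$. The diagonal entries of $u^{\pm1}$ have absolute value one, so the $\rho$th component of $\Tr(\gamma^{\pm1})$ has absolute value $\max_{i\in I_\rho}|a_i|^{\pm(l'-l)}$. As $e\geq2$, the element $y=\Tr(\gamma^{-1})\Tr(\gamma)$ is as required. It also follows that no block of $b=\Tr(\gamma^{-1})\gamma\in\cD$ is scalar.

Through $y$, the field $k_0=\Fp((y^{-1}))$ embeds in each $k_\rho$, and $\cB$ becomes a finite-dimensional $k_0$-algebra. Let $W$ be the $k_0$-span of $\cD$, which is a subalgebra. By (F2) we must show that $W=\cB$. Apply Lemma \ref{lem:bounded} to the action of $\Sigma$ on $\cB$ by conjugation. For $s\in V_{ij}$, the map $\lambda\mapsto u_{ij}(\lambda s)w$ is a bounded polynomial map on $k_0$, and so is constant. Hence $H$ normalises $W$.

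We work in one block, in coordinates where $c=1$. After conjugating $b$ by an element of $H$, we may assume that its entry $\beta=b_{21}$ in this block is nonzero. For any $b'\in W$, $s\in k_\rho$, $\lambda\in k_0$, and distinct $i,j$ in the block, $W$ contains
\[
u_{ij}(\lambda s)\,b'\,u_{ij}(-\lambda s)-b'=\lambda s\,[E_{ij},b']-\lambda^2s^2\,b'_{ji}E_{ij}.
\]
As $k_0$ is infinite, $W$ contains the two terms on the right separately. Taking $b'=b$ gives $\beta E_{12}\in W$. Taking $b'=\beta E_{12}$ and $(i,j)=(2,1)$ gives $s\beta(E_{22}-E_{11})\in W$ for all $s\in k_\rho$. Multiplying these, we get $k_\rho E_{12}\subset W$. Conjugation by signed permutation matrices, followed by taking products, now gives $M_e(k_\rho)\subset W$.
\end{proof}

\begin{theorem}\label{thm:converse}
Let $\mu$ be an ergodic $A$-invariant probability measure on $X$ with compact support, such that $h_\mu(a)>0$ for some $a\in A$. Then there are a block algebra $\cB$ of type $(e,m)$ with $e\mid m$, and a division lattice $\Lambda$ for $\cB$, such that
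\[
\supp\,\mu=A\,H(\cB)\,\Lambda .
\]
\end{theorem}

\begin{proof}
The description of the support follows from \eqref{eq:sigma}. Suppose that a nonzero $b\in\cB$ preserves $F\Lambda$ and is singular. A left null vector of a singular block can be completed to an element of $\SL_e(k_\rho)$, as $e\geq2$. So there is $h\in H$ such that $hb$ has a zero row. Choose $v\in\Lambda$ with $bv\neq0$. Then $hbv$ is a nonzero vector of $Fh\Lambda$ with a zero coordinate. This contradicts (F3), because $h\Lambda\in\supp\,\mu$.

Thus the nonzero elements of $\cD$ and of $\cD(\Lambda)$ are invertible matrices. Choose a nonzero $f\in\Fq[t]$ with $f\Lambda'\subset\Lambda$. The elements of $\cD$ which act as zero on the finite group $\Lambda'/f\Lambda'$ form a subgroup of finite index, and they lie in $\cD(\Lambda)$. So $\cD(\Lambda)$ is cocompact in $\cB$, by Lemma \ref{lem:cocompact}.

It remains to determine the indices $[k:k_\rho]$. The algebra $D=\Fp(y)\cD$ is finite-dimensional over $\Fp(y)$ and has no zero divisors, so it is a division algebra. Hence $\Fp(y)\Lambda'$ is a free $D$-module, say of rank $\ell$. Both $\cD\subset\cB$ and $\Lambda'\subset k^n$ are discrete cocompact $\Fp[y]$-modules. Tensoring with $k_0$ and using (F2), we find that $k^n\simeq\cB^\ell$ as a $\cB$-module. Comparing $k_\rho$-dimensions in the $\rho$th block gives $e\,[k:k_\rho]=\ell e^2$. So every $k_\rho$ has index $m=\ell e$.
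\end{proof}

\section{Entropy and dimension}\label{sect:dim}

Here we pass from measures to sets. The method is that of \cite{EKL}, but to get an exact value we use $n$ singular elements of $A$ simultaneously. We refer to \cite{Walters} for the standard properties of entropy.

Let $Y\subset X$ be nonempty, compact and $A$-invariant. Let $a^{(i)}\in A$ have $i$th diagonal entry $t^{n-1}$ and all other diagonal entries $t^{-1}$. Conjugation by $a^{(i)}$ multiplies the off-diagonal entries in row $i$ by $t^n$ and those in column $i$ by $t^{-n}$, and it fixes the others. So
\[
B_i(N,T):=\bigcap_{l=0}^T (a^{(i)})^{-l}K_N(a^{(i)})^{l}
=\{g\in K_N ~|~ |g_{ij}|\leq q^{-N-nT}\text{ for all }j\neq i\}.
\]
Fix $N>n$ such that $g\mapsto g\Lambda$ is injective on $K_{N-n}$ for all $\Lambda\in Y$. For $N'\geq N$, let $\cP(N')$ be the finite partition of $Y$ into its intersections with $K_{N'}$-orbits, and put
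\[
\cP_i(N',T)=\bigvee_{l=0}^T(a^{(i)})^{-l}\cP(N').
\]
Conjugation by $a^{(i)}$ maps $K_{N'}$ into $K_{N-n}$. By injectivity and induction on $T$, the atoms of $\cP_i(N',T)$ are the intersections of $Y$ with the $B_i(N',T)$-orbits.

\begin{lemma}\label{lem:max}
For each $i$ there is an ergodic $A$-invariant probability measure $\mu$ on $Y$ with $h_\mu(a^{(i)})=\htop(a^{(i)}|_Y)$.
\end{lemma}

\begin{proof}
If $N+nT_0\geq N'$, then $B_i(N,T+T_0)\cap K_{N'}\subset B_i(N',T)$. So each atom of $\cP_i(N,T+T_0)$ meets at most $[K_N:K_{N'}]$ atoms of $\cP_i(N',T)$. Letting first $T$ and then $N'$ tend to infinity, we get
\begin{equation}\label{eq:gen}
h_\mu(a^{(i)})=h_\mu(a^{(i)},\cP(N))
\end{equation}
for every $a^{(i)}$-invariant probability measure $\mu$ on $Y$. The atoms of $\cP(N)$ are open and closed, so entropy is an upper semicontinuous affine function of $\mu$.

By the variational principle, the measures of entropy $\htop(a^{(i)}|_Y)$ form a nonempty compact convex set. The abelian group $A$ acts on this set, and has a fixed point by the Markov--Kakutani theorem. The fixed points form a compact face of the set of $A$-invariant measures. Any extreme point of this face is ergodic.
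\end{proof}

\begin{lemma}\label{lem:entropy}
If $\mu$ is supported on $Y$ and is as in Theorem \ref{thm:converse}, then for all $i$
\[
h_\mu(a^{(i)})\leq \frac{n(e-1)}{m}\log q .
\]
\end{lemma}

\begin{proof}
We have $\supp\,\mu=C\Sigma\Lambda$ with $C\subset A$ compact and $\Sigma$ as in \eqref{eq:sigma}. Choose $N'$ such that $aB_i(N',T)a^{-1}\subset B_i(N,T)$ for all $a\in C$ and all $T$.

For $g\in\Sigma\cap K_{N'}$, the coset $B_i(N',T)g$ depends only on the ratios $g_{ij}/g_{ii}$, $j\neq i$, taken up to errors of size $q^{-N'-nT}$. These ratios are bounded and lie in $V_{ij}$. Exactly $e-1$ of the spaces $V_{ij}$ are nonzero, and each is a line over a local subfield of index $m$. By (F1) there are $O(q^{nT(e-1)/m})$ such cosets.

Now $\Sigma\Lambda$ is a finite union of $(\Sigma\cap K_{N'})$-orbits, and $C$ is covered by finitely many sets $(A\cap K_N)a$ with $a\in C$. Since $A\cap K_N\subset B_i(N,T)$, it follows that $\supp\,\mu$ meets $O(q^{nT(e-1)/m})$ atoms of $\cP_i(N,T)$. The result follows from \eqref{eq:gen}.
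\end{proof}

\begin{theorem}\label{thm:dim}
The Hausdorff and box dimensions of $Y$ coincide. Either they equal $n-1$, or $Y$ contains a compact set $AH(\cB)\Lambda$ as in Theorem \ref{thm:converse} and they equal $n-1+n(e-1)/m$.
\end{theorem}

\begin{proof}
Define $\delta$ by $\max_i\htop(a^{(i)}|_Y)=n\delta\log q$. Suppose that $\Lambda_1,\Lambda_2$ lie in the same atom of $\bigvee_i\cP_i(N,T)$. Then $\Lambda_2=g\Lambda_1$ for a unique $g\in K_N$, and this $g$ lies in every $B_i(N,T)$. So all off-diagonal entries of $g$ have absolute value at most $q^{-N-nT}$, which means that $g\in K_{N+nT}(A\cap K_N)$. Each atom is therefore covered by $q^{(n-1)nT}$ balls of radius $q^{-N-nT}$. The number of atoms is at most
\[
\prod_i|\cP_i(N,T)|\leq q^{n^2\delta T+o(T)} .
\]
Hence the upper box dimension of $Y$ is at most $n-1+n\delta$.

If $\delta=0$ we are done, because $Y$ contains an $A$-orbit, which has dimension $n-1$. If $\delta>0$, choose $i$ attaining the maximum and take $\mu$ from Lemma \ref{lem:max}. By Theorem \ref{thm:converse} its support is a set $AH(\cB)\Lambda\subset Y$, and $\delta\leq(e-1)/m$ by Lemma \ref{lem:entropy}. By Theorem \ref{thm:compact}, the Hausdorff dimension of $Y$ is at least
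\[
n-1+\frac{n(e-1)}{m}\geq n-1+n\delta .
\]
So equality holds throughout.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main1} and \ref{thm:main2}]
With $n=re$ and $m=\ell e$ we have $n(e-1)/m=(n-r)/\ell$. So Theorem \ref{thm:dim} gives the restriction on $\dim Y$ and the last assertion of Theorem \ref{thm:main1}. Theorems \ref{thm:exist} and \ref{thm:compact} show that every value with $r<n$ occurs. The value $n-1$ is attained by a compact orbit. One is obtained by rescaling the ring of integers of the field in Lemma \ref{lem:cyclic}, with $y=t$, and applying Dirichlet's unit theorem.

Let $X_1\subset X_2\subset\dots$ be compact open sets with union $X$. The set of lattices with bounded orbit is the union of the compact invariant sets $\{\Lambda ~|~ A\Lambda\subset X_j\}$, and each compact invariant set lies in one of these. Its Hausdorff dimension is therefore the largest value in Theorem \ref{thm:main1}, which is $2n-2$.
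\end{proof}

\section{New and existing results on products of linear forms}

Consider the $n$-tuples of independent linear forms $L_1,\dots,L_n$ in $n$ variables, each taken up to a scalar, such that
\begin{equation}\label{eq:forms}
\inf_{v\neq 0}|L_1(v)\cdots L_n(v)|>0,
\end{equation}
where $v$ runs over integral vectors. Over $\mathbb{R}$ these tuples form a set of Hausdorff dimension zero \cite{EKL}, and conjecturally a countable set. Over $k$, the example in \cite{HS} shows that for $n=4$ and $p=3$ they do not all come from closed orbits. That example is built from the counterexample in \cite{ANL} to the $t$-adic Littlewood conjecture. Our results give the size of this set for all parameters.

\begin{corollary}
The tuples satisfying \eqref{eq:forms} form a subset of $\mathbb{P}^{n-1}(k)^n$ of Hausdorff dimension $n-1$.
\end{corollary}

\begin{proof}
The map sending $g\in G$ to its rows, taken up to scalars, is locally a projection with fibre $A$. By Mahler's criterion, \eqref{eq:forms} holds exactly when the orbit of $g\,\Fq[t]^n$ is bounded. The Hausdorff and box dimensions of $A$ are both $n-1$, so the result follows from Theorem \ref{thm:main2}.
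\end{proof}

\textbf{Example:} For $n=3$ the compact invariant sets have dimension $2$ or $2+2/\ell$, so the largest values are $4$, $3$, $8/3$, $5/2$. For $n=4$ the dimensions are $3$, $3+2/\ell$ and $3+3/\ell$.

\textbf{Example:} Let $q=2$ and $n=e=m=3$. In Lemma \ref{lem:cyclic} take $P=y^2+y+1$. The field $M$ is generated by a root $\theta_0\in\FF_2((t^{-3}))$ of
\[
Z^3+(t^6+t^3+1)(Z+1),
\]
and the other roots are given by $\theta_{l+1}=\theta_l^2+t^3\theta_l$. For every $g\in\GL_3(\FF_2((t^{-3})))$, with rows and columns numbered from $0$, the forms
\[
L_i(v)=\sum_{l=0}^2g_{il}\,t^l\,(v_0+v_1\theta_l+v_2\theta_l^2),\qquad i=0,1,2,
\]
satisfy \eqref{eq:forms}. This single family already has the full dimension $2$.

\begin{remark}
Measures attached to local subfields appear in \cite{ELM}, where the example given is the non-compact orbit of $\SL_n(k')$ through the standard lattice. Division algebras have been used before to produce unexpected invariant sets, notably in Rees's example for cocompact real lattices (see \cite{EK}). The badly approximable complex numbers on anisotropic Hermitian circles \cite{Hines} are a rank one relative of the sets in Section \ref{sect:skew}.
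\end{remark}

\begin{remark}
Theorem \ref{thm:main1} determines the dimension of a compact invariant set, not the set itself. In particular it does not classify the invariant sets of dimension $n-1$, and it does not decide Littlewood's conjecture over $k$.
\end{remark}

\end{document}
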